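\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{res}[thm]{Result}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\pg}{\textnormal{PG}}
\newcommand{\one}{\mathbf 1}
\newcommand{\mq}{\mathcal Q}
\newcommand{\mc}{\mathcal C}
\newcommand{\mf}{\mathcal F}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}

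\title{Orthogonality graphs and Fourier extension from quadrics\\ in odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the $L^p\to L^r$ Fourier extension problem for paraboloids and spheres in $\FF_q^d$, with $q$ and $d$ odd.
The projective closure of such a surface is a hyperbolic or an elliptic quadric.
In the hyperbolic case, we prove the finite field restriction conjecture in the range $r\geq 2+4/d$, endpoint included.
In the elliptic case, we prove the $L^2\to L^{2+4/d}$ estimate.
For spheres in odd dimension, these appear to be the first estimates with $r$ below the Stein--Tomas exponent.
In dimension three we obtain $r=10/3$ over every field of odd order, where the published exponents for general $q$ were $32/9$, $18/5-\delta$, or $4$, depending on the surface.

The proof reduces the problem to bounding the eigenvalues of a family of orthogonality graphs.
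For paraboloids it is elementary.
\end{abstract}

\section{Introduction}

A function whose Fourier transform lives on a curved surface cannot be very concentrated.
Restriction theory measures this in terms of $L^r$ norms.
Mockenhaupt and Tao \cite{MT} introduced the finite field version of the subject, in which the main examples are quadrics.
Let $q$ be an odd prime power, let $\psi$ be a non-trivial additive character of $\FF_q$, and let $S\subset\FF_q^d$ be a paraboloid or a sphere of non-zero radius.
For $g:S\to\CC$ and $y\in\FF_q^d$, put
\[
 Eg(y)=\frac1{|S|}\sum_{\eta\in S}g(\eta)\psi(\eta\cdot y),
 \qquad
 \|g\|_{L^p}=\Big(\frac1{|S|}\sum_{\eta\in S}|g(\eta)|^p\Big)^{1/p}.
\]
Let $R^*(p\to r)$ be the smallest constant such that $\|Eg\|_r\leq R^*(p\to r)\|g\|_{L^p}$ for all $g$, where $\|\cdot\|_r$ refers to counting measure.
The problem is to decide for which exponents $R^*(p\to r)$ is bounded independently of $q$.
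If the largest affine subspaces in $S$ have dimension $k$, then it is necessary that
\begin{equation}\label{Eq:Necessary}
 r\geq\frac{2d}{d-1}
 \qquad\text{and}\qquad
 \frac{d-k}{r}\leq(d-1-k)\Big(1-\frac1p\Big).
\end{equation}
The \emph{restriction conjecture} is the assertion that these conditions suffice, see \cite{MT} and \cite[\S 1.1]{KPV}.

The Stein--Tomas argument bounds $R^*(2\to r)$ for $r\geq2+\frac4{d-1}$.
In even dimension, this has been improved to $r\geq2+\frac4d$ for paraboloids \cite{RS,IKL,Lew26a} and, very recently, for spheres \cite{PXeven}.
The same exponent appears in Tao's theorem \cite{Tao03} on the real paraboloid.
In odd dimension it had only been reached for some of the paraboloids with $k=\frac{d-3}2$.
In this paper, we reach it for every paraboloid and every sphere.
For odd $d\geq3$ there are two cases, and we prove the following in Theorem~\ref{Thm:Main}.
\begin{itemize}
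 \item If $k=\frac{d-1}2$, then the restriction conjecture holds for all $r\geq2+\frac4d$. This determines exactly which $p$ are admissible for these $r$.
 \item If $k=\frac{d-3}2$, then $R^*\left(2\to2+\frac4d\right)$ is bounded.
\end{itemize}
The bounds depend only on $d$, and $q$ need not be prime.
We do not prove the full conjecture: our results say nothing about $r<2+\frac4d$, and in the second case we do not reach the conjectured value of $p$.

Our approach shares its use of orthogonality graphs with the work of Adriaensen and De Boeck \cite{ADB} on the anisotropic points of a quadric.
They sort pairs of points according to how the line through them meets the quadric, and they find the spectrum of an orthogonality graph from the square of its adjacency matrix, which only sees this coarse information.
We attach a graph to every $z\in\FF_q^d$, by calling $\eta,\eta'\in S$ adjacent if $\eta+\eta'-z\in S$.
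These turn out to be orthogonality graphs, and the identity in Lemma~\ref{Lm:Regroup} shows that their eigenvalues control the level sets of $Eg$.
Each non-zero vector $x$ determines a projective point, namely the pole of the hyperplane that cuts out $S\cap(S-x)$.
The vectors giving anisotropic points make a small contribution.
The other vectors are governed by collinearity or tangency, and the spectra of these relations separate the two cases above.
We only need bounds on the eigenvalues, and not the multiplicities computed in \cite{ADB}.

Two further ingredients have precedents.
Koh, Pham, and Vinh \cite{KPV} used the tangency graph to prove $L^4$ estimates for spheres.
Lemma~\ref{Lm:Regroup} regroups the factors of a quartic form before an operator norm is taken, a device known in quantum information as partial transposition \cite{Peres}.

\paragraph{Overview.}
We fix notation and state the results that we quote in Section~\ref{Sec:Prel}, and we compare our theorem with the literature in Section~\ref{Sec:Known}.
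Section~\ref{Sec:Ortho} bounds the eigenvalues of an orthogonality graph on the points of a quadric; it is only needed for spheres.
In Section~\ref{Sec:Level} we bound the level sets of $Eg$, and in Section~\ref{Sec:Ext} we deduce the extension estimates.

\section{Preliminaries}\label{Sec:Prel}

From now on $q$ is an odd prime power and $V=\FF_q^d$.
Unless we say otherwise, $d=2m+1\geq3$.
We write $X\lesssim Y$ if $X\leq CY$ for a constant $C$ depending only on $d$.
The number of points of $\pg(n,q)$ is $\theta_n=\frac{q^{n+1}-1}{q-1}$.
The norms $\|\cdot\|_p$ and the inner product $\ip\cdot\cdot$ refer to counting measure, and $\|M\|$ is the operator norm of a matrix $M$.
We write $M\preceq M'$ if $M'-M$ is positive semidefinite.
The symbol $[\mathrm P]$ equals $1$ if the statement $\mathrm P$ holds, and $0$ otherwise.

\subsection{Paraboloids and spheres}

\begin{df}
 Let $S=\{\xi\in V: F(\xi)=0\}$.
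 \begin{itemize}
  \item We call $S$ a \emph{paraboloid} if $F(\xi)=Q(\xi)-\xi_d$, with $Q$ a non-degenerate quadratic form in $\xi_1,\dots,\xi_{d-1}$. In this case we put $\mc=\{0\}$.
  \item We call $S$ a \emph{sphere} if $F(\xi)=Q(\xi)-j$, with $Q$ a non-degenerate quadratic form on $V$ and $j\neq0$. In this case we put $\mc=\{0,4j\}$.
 \end{itemize}
 A vector $x\in V$ is \emph{singular} if $Q(x)\in\mc$, and \emph{regular} otherwise.
\end{df}

Let $B$ be the symmetric bilinear form with $B(x,x)=Q(x)$.
Since $F$ has quadratic part $Q$,
\begin{equation}\label{Eq:Parallelogram}
 F(\eta+\eta'-z)=2B(\eta-z,\eta'-z)-F(z)
 \qquad\text{for all }\eta,\eta'\in S,\ z\in V.
\end{equation}
The homogenisation of $F$ is a non-degenerate quadratic form $\kappa$ on $V\oplus\FF_q$.
It defines a quadric $\mq^\eps(d,q)$ in $\pg(d,q)$, which is hyperbolic ($\eps=1$) or elliptic ($\eps=-1$), and $S$ is its affine part.
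We call $S$ \emph{hyperbolic} or \emph{elliptic} accordingly.
In the notation of \eqref{Eq:Necessary}, these are the cases $k=m$ and $k=m-1$.
For example, the paraboloid $\xi_d=\xi_1^2+\dots+\xi_{d-1}^2$ is elliptic if $d\equiv q\equiv3\pmod4$, and hyperbolic otherwise.
A paraboloid has $q^{d-1}$ points, and a sphere has $q^{d-1}+\eps q^m$ points.

\begin{rmk}
 For $x\neq0$, the equation $F(\xi+x)=F(\xi)$ defines a hyperplane of $\pg(d,q)$, whose pole is anisotropic precisely when $x$ is regular.
 On a sphere, $\eta-\eta'$ is singular precisely when $\eta=\pm\eta'$ or the anisotropic points $\langle\eta\rangle$ and $\langle\eta'\rangle$ span a tangent line to the quadric $Q=0$.
 This is the tangency relation of \cite[\S 3.3]{ADB}.
\end{rmk}

\subsection{Orthogonality graphs}

\begin{df}
 Let $\beta$ be a non-degenerate symmetric bilinear form on $\FF_q^{n+1}$, $n\geq1$, and let $X$ be a set of points of $\pg(n,q)$.
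 The \emph{orthogonality matrix} $O_\beta(X)$ is the matrix on $X\times X$ with entries $[\beta(y,y')=0]-\frac1q$.
\end{df}

Thus $O_\beta(X)=A-\frac1qJ$, where $A$ is the adjacency matrix of the orthogonality graph on $X$, loops included, and $J$ is the all-one matrix.
Shrinking $X$ gives a principal submatrix, so upper and lower bounds on the eigenvalues pass to subsets.
The next lemma is the basic instance of the squaring argument, see \cite{AK} and \cite[\S 5]{ADB}.

\begin{lm}\label{Lm:Ortho}
 For every $X$ we have $\|O_\beta(X)\|\leq q^{\frac{n-1}2}$.
\end{lm}

\begin{proof}
 We may assume that $X$ contains all points.
 Then $A^2=q^{n-1}I+\theta_{n-2}J$, so on $\one^\perp$ the eigenvalues are $\pm q^{\frac{n-1}2}$.
 The eigenvalue of $O_\beta(X)$ on the all-one vector $\one$ is $\theta_{n-1}-\theta_n/q=-1/q$.
\end{proof}

We write $\mq^0(2m,q)$ for the parabolic quadric.

\begin{res}[{\cite[Chapter 2]{BVM}}]\label{Res:Collinear}
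 The quadric $\mq^\eps(n,q)$, $n\geq2$, has $\theta_{n-1}+\eps q^{\frac{n-1}2}$ points, and a tangent hyperplane contains $\theta_{n-2}+\eps q^{\frac{n-1}2}$ of them.
 The eigenvalues of its collinearity graph on $\one^\perp$ lie in $\{-1\pm q^{m-1}\}$ if $n=2m$, and in $\{-1+\eps q^m,\,-1-\eps q^{m-1}\}$ if $n=2m+1$.
\end{res}

For a conic and for $\mq^-(3,q)$ the graph has no edges, and the last statement is trivial.

\begin{lm}\label{Lm:Isotropic}
 Suppose that $X$ is contained in the quadric $\mq^\eps(n,q)$ with equation $\beta(y,y)=0$.
 \begin{enumerate}
  \item If $n=2m$, then $\|O_\beta(X)\|\leq q^{m-1}$.
  \item If $n=2m+1$, then $-q^{m-1}I\preceq\eps O_\beta(X)\preceq q^mI$.
 \end{enumerate}
\end{lm}

\begin{proof}
 We may assume that $X$ is the whole quadric.
 Then $A-I$ is the adjacency matrix of the collinearity graph, and Result~\ref{Res:Collinear} gives the eigenvalues on $\one^\perp$.
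 The eigenvalue of $O_\beta(X)$ on $\one$ is $\eps q^{\frac{n-3}2}(q-1)-\frac1q$, which satisfies the same bounds.
\end{proof}

\subsection{Fourier analysis}

For $h,H\in\CC^V$ we put
\[
 \widehat h(x)=q^{-d}\sum_{y\in V}h(y)\psi(-x\cdot y),
 \qquad
 H^\vee(y)=\sum_{x\in V}H(x)\psi(x\cdot y).
\]
These transforms are inverse to each other, and $\|H^\vee\|_2^2=q^d\|H\|_2^2$.
The convolution $(H*a)(\zeta)=\sum_\eta H(\zeta-\eta)a(\eta)$ satisfies $(H*a)^\vee=H^\vee a^\vee$.
The following bounds are obtained by completing the square, which leaves Gauss sums and a Sali\'e sum.

\begin{res}[{see e.g.\ \cite{IK}}]\label{Res:Gauss}
 Let $Q$ be a non-degenerate quadratic form on $\FF_q^n$, and let $y\in\FF_q^n$ and $c\in\FF_q$.
 For $t\neq0$, the sum $\gamma_t=\sum_x\psi\big(t(Q(x)-c)+x\cdot y\big)$ has modulus $q^{n/2}$.
 If $n$ is odd, then $\big|\sum_{t\neq0}\gamma_t\big|\leq2q^{\frac{n+1}2}$.
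\end{res}

\subsection{Varieties and algebraic groups}

The results of this subsection are only used in Section~\ref{Sec:Ortho}.
Varieties need not be irreducible.

\begin{res}[\cite{Bombieri}]\label{Res:Bombieri}
 Let $Y$ be defined over $\FF_q$ by $s$ equations of degree at most $D$ in $n$ variables.
 Then $|Y(\FF_{q^\nu})|=\sum_i\pm\alpha_i^\nu$ for all $\nu\geq1$, where the signs and the numbers $\alpha_i\in\CC$ are independent of $\nu$, and there are at most $(4D+9)^{n+s}$ terms.
\end{res}

Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\CC$.
A \emph{sheaf} is a constructible $\Ql$-sheaf $\mf$, and $t_{\mf,\nu}$ denotes its Frobenius trace function on $\FF_{q^\nu}$-points.
A sheaf is \emph{mixed} if it has a finite filtration whose quotients are pointwise pure of integer weights.

\begin{res}[{Grothendieck's trace formula and \cite[Th\'eor\`eme 3.3.1]{Deligne}}]\label{Res:Deligne}
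 Let $\pi:Y\to X$ be a morphism of varieties over $\FF_q$, and let $\mf$ be a sheaf on $Y$, mixed of weights at most $w$.
 Then $R^i\pi_!\mf$ is mixed of weights at most $w+i$, and for $x\in X(\FF_{q^\nu})$,
 \[
  \sum_{y\in\pi^{-1}(x)(\FF_{q^\nu})}t_{\mf,\nu}(y)=\sum_i(-1)^i\,t_{R^i\pi_!\mf,\nu}(x).
 \]
\end{res}

\begin{res}[{\cite[Proposition 2.2]{Borel}}]\label{Res:Borel}
 Two closed connected subgroups $U_1,U_2$ of an algebraic group over an algebraically closed field generate a closed connected subgroup, which equals $(U_1U_2)^s$ for some $s$.
\end{res}

Let $W$ be a vector space over $\FF_q$ with a non-degenerate symmetric bilinear form $\beta$.
Give $W\oplus W$ the symplectic form $((x,y),(x',y'))\mapsto\beta(x,y')-\beta(y,x')$.
For a $\beta$-self-adjoint linear map $A$, define unitary operators on $\CC^W$ by
\[
 D_Af(y)=\psi\left(\tfrac12\beta(Ay,y)\right)f(y),
 \qquad
 \Phi f(y)=|W|^{-1/2}\sum_{y'\in W}\psi(\beta(y,y'))f(y').
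\]

\begin{res}[{The Weil representation, see \cite{Gerardin}}]\label{Res:Weil}
 There is a map $\omega$ from $\Sp(W\oplus W)$ to the unitary operators on $\CC^W$, multiplicative up to scalars of modulus one, such that for every self-adjoint $A$,
 \[
  \omega\begin{pmatrix}I&0\\A&I\end{pmatrix}=D_A,
  \qquad
  \omega\begin{pmatrix}I&-A\\0&I\end{pmatrix}=\Phi D_A\Phi^{-1}.
 \]
\end{res}

\section{The known extension estimates}\label{Sec:Known}

None of the results in this section is used in our proofs.

\subsection{Even dimension}

For even $d$ we have $k=\frac{d-2}2$, so \eqref{Eq:Necessary} allows an $L^2\to L^r$ estimate only if $r\geq2+\frac4d$.
For paraboloids this estimate is due to Mockenhaupt and Tao \cite{MT} for $d=2$, Rudnev and Shkredov \cite{RS} for $d=4$, Iosevich, Koh, and Lewko \cite{IKL} for $d\geq8$, and, at the endpoint, Lewko \cite{Lew26a} for $d=6$.
Pham and Xue \cite{PXeven} proved it for spheres in all even dimensions.

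\subsection{Paraboloids in odd dimension}

For the elliptic paraboloid in $\FF_q^3$, the conjecture predicts an $L^2\to L^3$ estimate.
Mockenhaupt and Tao obtained $r>18/5$, and Lewko \cite{Lew24} obtained $r>32/9$.
Over prime fields, Lewko \cite{Lew26b} and Miao and Xie \cite{MX} recently reached $r>10/3$ by means of a Szemer\'edi--Trotter theorem, which fails in that form over fields with large subfields.
We obtain $r=10/3$ for all odd $q$.
For $d\geq7$ and $d\equiv q\equiv3\pmod4$, the $L^2\to L^{2+4/d}$ estimate for the elliptic paraboloid is due to Koh, Pham, and Vinh \cite{KPV}, so this case of our theorem is not new.

For hyperbolic paraboloids, the Stein--Tomas exponent is optimal when $p=2$, and any improvement needs $p>2$.
Using Kakeya estimates, Lewko \cite{Lew19} reached $r=18/5-\delta$ for $d=3$ and $r=2+\frac4{d-1}-\delta_d$ in general, for small positive $\delta$ and $\delta_d$.
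We reach $r=2+\frac4d$ with the optimal $p$.
For $d=3$ this is an $L^{5/2}\to L^{10/3}$ estimate.

\subsection{Spheres in odd dimension}

Iosevich and Koh \cite{IK} proved the Stein--Tomas estimate for spheres.
For elliptic spheres, the range of $p$ in the $L^p\to L^4$ estimate was improved in \cite{KPV,PXodd}.
We know of no earlier estimate with $r<2+\frac4{d-1}$ for a sphere in odd dimension.

\section{Orthogonality graphs on the points of a quadric}\label{Sec:Ortho}

Let $\beta$ and $b$ be two non-degenerate symmetric bilinear forms on $W=\FF_q^{d+1}$.
Define $\Theta$ by $b(y,y')=\beta(\Theta y,y')$, so that $\Theta$ is invertible and $\beta$-self-adjoint.
The hyperplane $\beta(y,\cdot)=0$ has pole $\Theta^{-1}y$ with respect to $b$.
We consider the affine points of the quadric of $b$ for which this pole is anisotropic:
\begin{equation}\label{Eq:X}
 X=\left\{y\in W: y_{d+1}=1,\ b(y,y)=0,\ b(\Theta^{-1}y,\Theta^{-1}y)\neq0\right\}.
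\end{equation}
We will improve Lemma~\ref{Lm:Ortho} by a factor of order $\sqrt q$ for this set.
First we show that any saving over the extension fields of $\FF_q$ implies the full saving, and then we find some saving.

\subsection{Two lemmas on point counts}

The use of integrality to strengthen a weak spectral bound is familiar from Tao's algebraic regularity lemma \cite{Tao15}.
The two lemmas below are consequences of Deligne's theorem in this spirit.
We claim no novelty for them, but prove them in the form that we need.
The symbols $O$ and $o$ refer to $\nu\to\infty$, with everything else fixed.

\begin{df}
 A \emph{counting function} on a variety $Y$ over $\FF_q$ is a sequence of functions $t_\nu:Y(\FF_{q^\nu})\to\RR$ of the form
 $t_\nu(y)=\sum_i\pm q^{\nu e_i}|\pi_i^{-1}(y)(\FF_{q^\nu})|$,
 for finitely many fixed signs, integers $e_i$, and morphisms $\pi_i:Y_i\to Y$ over $\FF_q$.
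\end{df}

\begin{lm}\label{Lm:MeanSquare}
 Let $(t_\nu)$ be a counting function and let $s$ be an integer.
 If $\|t_\nu\|_2^2=o(q^{\nu(s+1)})$, then $\|t_\nu\|_2^2=O(q^{\nu s})$.
\end{lm}

\begin{proof}
 By Result~\ref{Res:Deligne}, $t_\nu$ is an integer combination of trace functions of mixed sheaves.
 Hence we can partition $Y$ into finitely many smooth connected locally closed subvarieties $Z$, on each of which $t_\nu=\sum_\mf n_\mf t_{\mf,\nu}$.
 Here the $\mf$ are pairwise non-isomorphic irreducible lisse sheaves on $Z$, each pure of integer weight, and the $n_\mf$ are non-zero integers.

 Take a part $Z$ for which this sum is not empty.
 Let $e=\dim Z$, let $w$ be the largest weight that occurs, and let $\Sigma_\nu$ be the sum of $t_\nu^2$ over $Z(\FF_{q^\nu})$.
 Then $\Sigma_\nu=O(q^{\nu(e+w)})$, so it suffices to show that $e+w\leq s$.
 If $\mf'$ has weight $w$, then $\overline{t_{\mf',\nu}}=q^{\nu w}t_{\mf'^\vee,\nu}$.
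 By Result~\ref{Res:Deligne}, the smaller weights and the cohomology in degrees below $2e$ are negligible, and
 \[
  q^{-\nu(e+w)}\Sigma_\nu
  =\sum_{\mf,\mf'\text{ of weight }w}n_\mf n_{\mf'}\Tr\left(\Fr^\nu\mid H_c^{2e}(\overline Z,\mf\otimes\mf'^\vee)(e)\right)+o(1),
 \]
 where $\overline Z$ is the base change to $\overline\FF_q$.
 By Poincar\'e duality, the cohomology group on the right is dual to $\Hom_{\overline Z}(\mf,\mf')$.
 Frobenius acts on it with eigenvalues of modulus one.
 The action is semisimple, since in characteristic zero a tensor product of semisimple representations is semisimple.
 So the multiplicity of the eigenvalue $1$ is $\dim\Hom_Z(\mf,\mf')=[\mf=\mf']$.
 It follows that the Ces\`aro means of $q^{-\nu(e+w)}\Sigma_\nu$ converge to the sum of $n_\mf^2$ over the $\mf$ of weight $w$, which is positive.
 The hypothesis now gives $e+w<s+1$, and both sides are integers.
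\end{proof}

\begin{lm}\label{Lm:Gap}
 Let $Y$ be an affine variety over $\FF_q$, let $\varphi(y,y')$ be a polynomial over $\FF_q$ with $\varphi(y,y')=\varphi(y',y)$, and let $w$ be an integer.
 Let $M_\nu$ be the matrix on $Y(\FF_{q^\nu})$ with entries $[\varphi(y,y')=0]-q^{-\nu}$.
 If $\|M_\nu\|^2=o(q^{\nu(w+1)})$, then $\|M_1\|^2\leq Cq^w$.
 Here $C$ depends only on the number of variables, the number and degrees of the equations of $Y$, and the degree of $\varphi$.
\end{lm}

\begin{proof}
 Fix $y_0\in Y(\FF_q)$, and let $v_{n,\nu}$ be the column of $M_\nu^n$ indexed by $y_0$.
 For $n\geq1$,
 \begin{equation}\label{Eq:Walks}
  v_{n,\nu}(y_n)=\sum_{K\subseteq\{1,\dots,n\}}(-q^{-\nu})^{n-|K|}
  \left|\left\{(y_1,\dots,y_{n-1})\in Y(\FF_{q^\nu})^{n-1}:\varphi(y_{i-1},y_i)=0\text{ for }i\in K\right\}\right|,
 \end{equation}
 so $v_{n,\nu}$ is a counting function.
 We claim that $\|v_{n,\nu}\|_2^2=O(q^{\nu nw})$ for each $n$.
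 This is clear for $n=0$.
 If it holds for $n$, then the hypothesis gives $\|v_{n+1,\nu}\|_2^2=o(q^{\nu((n+1)w+1)})$, and Lemma~\ref{Lm:MeanSquare} gives the claim for $n+1$.

 Since $M_\nu$ is symmetric, $\|v_{n,\nu}\|_2^2=v_{2n,\nu}(y_0)$.
 By \eqref{Eq:Walks} and Result~\ref{Res:Bombieri}, this equals $\sum_ic_i\alpha_i^\nu$, for distinct non-zero $\alpha_i$ and non-zero integers $c_i$ with $\sum_i|c_i|\leq C^n$, where $C$ is as in the statement.
 By the claim, the generating function $\sum_ic_i\alpha_ix/(1-\alpha_ix)$ has no pole with $|x|<q^{-nw}$.
 Hence $|\alpha_i|\leq q^{nw}$ for all $i$, and $v_{2n,1}(y_0)\leq C^nq^{nw}$.
 Summing over $y_0$ gives
 $\|M_1\|^{2n}\leq\Tr(M_1^{2n})\leq|Y(\FF_q)|\,C^nq^{nw}$.
 Now take $n$-th roots and let $n\to\infty$.
\end{proof}

\subsection{The eigenvalue bound}

Let $X_\nu$ be the set defined by \eqref{Eq:X} over $\FF_{q^\nu}$, and let $M_\nu=O_\beta(X_\nu)$.

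\begin{lm}\label{Lm:Saving}
 We have $\|M_\nu\|=o\big(q^{\nu\frac{d-1}2}\big)$.
\end{lm}

\begin{proof}
 We begin by identifying an algebraic group.
 Let $R$ be the algebra over $\overline\FF_q$ generated by $I$ and $\Theta^2$, and put
 \[
  \Gamma=\left\{\begin{pmatrix}r_1&r_2\Theta\\r_3\Theta^{-1}&r_4\end{pmatrix}: r_i\in R,\ r_1r_4-r_2r_3=I\right\},
  \quad
  u_1(t)=\begin{pmatrix}I&0\\t\Theta&I\end{pmatrix},
  \quad
  u_2(t)=\begin{pmatrix}I&-t\Theta\\0&I\end{pmatrix}.
 \]
 The blocks commute and are self-adjoint, so $\Gamma$ is a subgroup of the symplectic group.
 It is defined over $\FF_q$, isomorphic to $\SL_2(R)$, and of dimension $3\dim R$.
 Since $R$ is a product of local rings, $\SL_2(R)$ is generated by elementary matrices, so $\Gamma$ is connected.

 Let $\mathsf e,\mathsf f,\mathsf h$ be the standard basis of $\mathfrak{sl}_2$.
 The tangent vectors of $u_1$ and $u_2$ correspond to $\Theta^2\mathsf f$ and $-\mathsf e$ in $\mathfrak{sl}_2(R)$, and their bracket is $\Theta^2\mathsf h$.
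 Repeated brackets with this element give non-zero multiples of $\Theta^{2i}\mathsf e$ and $\Theta^{2i+2}\mathsf f$ for all $i\geq0$, because $q$ is odd.
 As $\Theta^2$ is a unit of $R$, these span $R\mathsf e+R\mathsf f$, which generates $\mathfrak{sl}_2(R)$.
 So the closed subgroup generated by all $u_1(t)$ and $u_2(t)$ has dimension $3\dim R$, and equals $\Gamma$.
 By Result~\ref{Res:Borel}, for some $s$ the morphism
 \[
  \mu:\mathbb A^{2s}\to\Gamma,
  \qquad
  \mu(t_1,\dots,t_{2s})=u_1(t_1)u_2(t_2)\cdots u_1(t_{2s-1})u_2(t_{2s}),
 \]
 is surjective.
 Over a dense open subset of $\Gamma$, its fibres have dimension $2s-\dim\Gamma$ and bounded degree, hence $O(q^{\nu(2s-\dim\Gamma)})$ points over $\FF_{q^\nu}$.
 The other fibres lie in a proper closed subset of $\mathbb A^{2s}$.
 Also $|\Gamma(\FF_{q^\nu})|=O(q^{\nu\dim\Gamma})$.
 Writing $\mathbb E$ for an average, we conclude that uniformly over all functions $\phi:\Gamma(\FF_{q^\nu})\to[0,1]$,
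 \begin{equation}\label{Eq:Flat}
  \mathbb E_{t\in\FF_{q^\nu}^{2s}}\,\phi(\mu(t))=O\left(q^{-\nu}+\mathbb E_{\gamma\in\Gamma(\FF_{q^\nu})}\,\phi(\gamma)\right).
 \end{equation}

 Now work over $\FF_{q^\nu}$, and use the notation of Result~\ref{Res:Weil} for this field.
 Take a unit vector $v\in\CC^{X_\nu}$.
 Define a unit vector $f$ by $f(ty)=(q^\nu-1)^{-1/2}v(y)$ for $y\in X_\nu$ and $t\neq0$, and $f=0$ elsewhere.
 The entries of $M_\nu$ equal $q^{-\nu}\sum_{t\neq0}\psi(t\beta(y,y'))$, so
 \begin{equation}\label{Eq:ToFourier}
  \ip{M_\nu v}v=q^{\nu\frac{d-1}2}\ip{\Phi f}f.
 \end{equation}
 The operator $P_1=\mathbb E_tD_{t\Theta}$ is multiplication by $[b(y,y)=0]$, so it is an orthogonal projection fixing $f$.
 The orthogonal projection $P_2=\Phi P_1\Phi^{-1}$ fixes $\Phi f$.
 Put $\phi(\gamma)=|\ip{\omega(\gamma)f}f|$.
 Applying Jensen's inequality to the spectrum of $P_1P_2P_1$, we find
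 \begin{equation}\label{Eq:Jensen}
  |\ip{\Phi f}f|^{2s}\leq\|P_2f\|_2^{2s}=\ip{P_1P_2P_1f}f^s\leq\ip{(P_1P_2)^sf}f\leq\mathbb E_t\,\phi(\mu(t)).
 \end{equation}

 It remains to bound the average of $\phi$, and here we use the anisotropy in \eqref{Eq:X}.
 Let $f_c$ be the restriction of $f$ to the set where $\beta(\Theta^{-1}y,y)=c$.
 This quadratic form equals $b(\Theta^{-1}y,\Theta^{-1}y)$, so it takes each value at most twice on the multiples of a vector of $X_\nu$.
 Hence $\|f_c\|_2^2\leq2/(q^\nu-1)$.
 For every unit vector $f'$, orthogonality of characters and the disjointness of the supports of the $f_c$ give
 \[
  \mathbb E_t\left|\ip{D_{t\Theta^{-1}}f}{f'}\right|^2=\sum_c|\ip{f_c}{f'}|^2\leq\frac2{q^\nu-1}.
 \]
 The operators $D_{t\Theta^{-1}}$ come from a subgroup of $\Gamma(\FF_{q^\nu})$.
 Taking $f'=\omega(\gamma)^{-1}f$, we see that $\phi^2$ has average at most $2/(q^\nu-1)$ on each left coset of this subgroup.
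 Thus $\mathbb E_\gamma\phi(\gamma)=O(q^{-\nu/2})$.
 By \eqref{Eq:Flat} and \eqref{Eq:Jensen}, $\ip{\Phi f}f=O(q^{-\nu/(4s)})$ uniformly in $v$, and the lemma follows from \eqref{Eq:ToFourier}.
\end{proof}

\begin{thm}\label{Thm:Quadric}
 The set $X$ defined in \eqref{Eq:X} satisfies $\|O_\beta(X)\|\lesssim q^{\frac{d-2}2}$.
\end{thm}

\begin{proof}
 Add a variable for the inverse of $b(\Theta^{-1}y,\Theta^{-1}y)$.
 Then $X_\nu$ is the set of $\FF_{q^\nu}$-points of a variety given by three equations of degree at most $3$ in $d+2$ variables.
 By Lemma~\ref{Lm:Saving}, we can apply Lemma~\ref{Lm:Gap} with $\varphi=\beta$ and $w=d-2$.
 The resulting constant depends only on $d$.
\end{proof}

\section{Level sets of the extension operator}\label{Sec:Level}

Let $S$ be a paraboloid or a sphere.
Throughout this section, $a\in\CC^V$ is supported on $S$ and $\|a\|_2=1$.
Then $\rho=q^{-d}|a^\vee|^2$ is a probability distribution on $V$, and we write $\rho(G)=\sum_{y\in G}\rho(y)$.
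For every $h\in\CC^V$, Parseval's identity gives
\begin{equation}\label{Eq:Parseval}
 \sum_yh(y)\rho(y)=\sum_{\zeta\in S}(\widehat h*a)(\zeta)\overline{a(\zeta)},
 \qquad
 \sum_y|h(y)|^2\rho(y)=\|\widehat h*a\|_2^2.
\end{equation}
To bound $\rho(G)$, we will let $h$ be the characteristic function of $G$, and treat the values of $\widehat h$ on the regular and on the singular vectors separately.

\subsection{The regular vectors}

For $z\in V$, let $M_z$ be the symmetric matrix on $S\times S$ with entries $[\eta+\eta'-z\in S]-\frac1q$.

\begin{lm}\label{Lm:Regroup}
 Let $H\in\CC^V$, and define $u_z\in\CC^S$ by $u_z(\eta)=a(\eta)\overline{H(\eta-z)}$.
 Then $\sum_z\|u_z\|_2^2=\|H\|_2^2$, and
 \[
  \sum_{\zeta\in S}|(H*a)(\zeta)|^2=\frac1q\|H*a\|_2^2+\sum_{z\in V}\ip{M_zu_z}{u_z}.
 \]
\end{lm}

\begin{proof}
 The first statement is immediate. For the second, we expand
 \[
  \sum_{\zeta\in V}\Big([\zeta\in S]-\frac1q\Big)|(H*a)(\zeta)|^2
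  =\sum_{\eta,\eta'\in S}\sum_{\zeta\in V}\Big([\zeta\in S]-\frac1q\Big)a(\eta)H(\zeta-\eta)\overline{a(\eta')H(\zeta-\eta')}.
 \]
 For fixed $\eta$ and $\eta'$, substitute $\zeta=\eta+\eta'-z$.
 Then $\zeta-\eta=\eta'-z$ and $\zeta-\eta'=\eta-z$, so the summand becomes $M_z(\eta,\eta')u_z(\eta)\overline{u_z(\eta')}$.
\end{proof}

\begin{prop}\label{Prop:Regular}
 If $H\in\CC^V$ vanishes on the singular vectors, then
 \[
  \sum_{\zeta\in S}|(H*a)(\zeta)|^2\lesssim\frac1q\|H*a\|_2^2+q^{\frac{d-2}2}\|H\|_2^2.
 \]
\end{prop}

\begin{proof}
 We use Lemma~\ref{Lm:Regroup}.
 The vector $u_z$ is supported on $S_z=\{\eta\in S:\eta-z\text{ is regular}\}$.
 By \eqref{Eq:Parallelogram}, the entries of $M_z$ are $[2B(\eta-z,\eta'-z)=F(z)]-\frac1q$.
 There are four cases.
 In the first three, we show that the restriction of $M_z$ to $S_z$ has norm $\lesssim q^{\frac{d-2}2}$.
 This suffices for those $z$, since $\sum_z\|u_z\|_2^2=\|H\|_2^2$.
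 \begin{itemize}
  \item \emph{$S$ is a sphere and $z\in S$.}
  For $\eta\in S_z$, the vector $x=\eta-z$ satisfies $Q(x)=-2B(x,z)\neq0$, and no other non-zero multiple of $x$ satisfies this equation.
  So $\eta\mapsto\langle\eta-z\rangle$ maps $S_z$ injectively to the anisotropic points of $\pg(d-1,q)$.
  The restriction of $M_z$ is the orthogonality matrix of the image with respect to $B$, and Lemma~\ref{Lm:Ortho} applies.

  \item \emph{$S$ is a sphere and $z\notin S$.}
  On $V\oplus\FF_q$, consider the non-degenerate forms
  \[
   b\big((\xi,t),(\xi',t')\big)=B(\xi,\xi')-jtt',
   \qquad
   \beta\big((\xi,t),(\xi',t')\big)=2B(\xi-tz,\xi'-t'z)-F(z)tt'.
  \]
  Take $\eta\in S$ and put $x=\eta-z$.
  Since $F(z)+2B(x,z)+Q(x)=0$, we have $\beta((\eta,1),(\xi',t'))=2B(x,\xi')+Q(x)t'$.
  So in the notation of Section~\ref{Sec:Ortho}, $\Theta^{-1}(\eta,1)=(2x,-Q(x)/j)$.
  The quadratic form of $b$ takes the value $Q(x)(4j-Q(x))/j$ on this vector, which is non-zero precisely when $x$ is regular.
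  Hence the set \eqref{Eq:X} is $S_z\times\{1\}$, and Theorem~\ref{Thm:Quadric} applies.

  \item \emph{$S$ is a paraboloid and $z\notin S$.}
  Let $v$ consist of the first $d-1$ coordinates of $\eta-z$.
  Then $\eta\mapsto\langle(v,1)\rangle$ maps $S$ injectively into $\pg(d-1,q)$.
  The matrix $M_z$ is the orthogonality matrix of the image with respect to the non-degenerate form $2B(v,v')-F(z)tt'$, and Lemma~\ref{Lm:Ortho} applies.

  \item \emph{$S$ is a paraboloid and $z\in S$.}
  Here we also need to use the sum over $z$.
  Identify $S$ with $\FF_q^{d-1}$ through the first $d-1$ coordinates, and let $z$ correspond to $w$.
  If $\eta$ corresponds to $w+v$, then $\eta-z=(v,Q(v)+2B(v,w))$.
  For every anisotropic point $L$ of $\pg(d-2,q)$, seen as a one-dimensional subspace, put
  \[
   Y_w(L)=\sum_{v\in L\setminus\{0\}}a(w+v)\overline{H(v,Q(v)+2B(v,w))}.
  \]
  The entry $[B(v,v')=0]-\frac1q$ of $M_z$ only depends on $\langle v\rangle$ and $\langle v'\rangle$.
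  So $\ip{M_zu_z}{u_z}=\ip{OY_w}{Y_w}$, where $O$ is the orthogonality matrix on the anisotropic points.
  By Lemma~\ref{Lm:Ortho}, this is at most $q^{\frac{d-3}2}\sum_L|Y_w(L)|^2$.
  By the Cauchy--Schwarz inequality,
  \[
   |Y_w(L)|^2\leq\Big(\sum_{v\in L}|a(w+v)|^2\Big)\Big(\sum_{v\in L\setminus\{0\}}|H(v,Q(v)+2B(v,w))|^2\Big).
  \]
  As $L$ is anisotropic, we can write $w=w_1+w_2$ uniquely with $w_1\in L$ and $w_2\in L^\perp$.
  The first factor only depends on $w_2$, and its sum over $w_2$ is $1$.
  The second factor only depends on $w_1$, and its sum over $w_1$ is $\sum_{v\in L\setminus\{0\}}\sum_{t\in\FF_q}|H(v,t)|^2$.
  Summing over $L$ yields $\sum_{z\in S}\ip{M_zu_z}{u_z}\leq q^{\frac{d-3}2}\|H\|_2^2$.\qedhere
 \end{itemize}
\end{proof}

\subsection{The singular vectors}

Define matrices $T_0$ and $T$ on $S\times S$ by
\[
 T_0(\eta,\eta')=[Q(\eta-\eta')=0]-\frac1q,
 \qquad
 T(\eta,\eta')=[\eta-\eta'\text{ is singular}]-\frac{|\mc|}q.
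\]

\begin{lm}\label{Lm:T}
 If $S$ is elliptic, then $T\preceq2q^{m-1}I$.
 If $S$ is hyperbolic, then $T_1=T_0+q^{m-1}I$ satisfies $0\preceq T_1\preceq2q^mI$ and $T\preceq2T_1$.
\end{lm}

\begin{proof}
 For $\eta,\eta'\in S$ we have $Q(\eta-\eta')=\kappa((\eta,1)-(\eta',1))$, which vanishes precisely when the isotropic vectors $(\eta,1)$ and $(\eta',1)$ are orthogonal.
 So Lemma~\ref{Lm:Isotropic} gives $-q^{m-1}I\preceq\eps T_0\preceq q^mI$.
 For a paraboloid $T=T_0$, and the lemma follows.

 For a sphere, $Q(\eta-\eta')=4j$ is equivalent to $Q(\eta+\eta')=0$.
 Hence $T=2T_0P$, where $P$ is the orthogonal projection onto the even functions on $S$.
 Since $P$ commutes with $T_0$, we have $T=2PT_0P$.
 This is $\preceq2q^{m-1}I$ in the elliptic case, and $\preceq2PT_1P\preceq2T_1$ in the hyperbolic case.
\end{proof}

For $y\in V$, define the unit vector $a_y\in\CC^S$ by $a_y(\eta)=a(\eta)\psi(\eta\cdot y)$.
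In the hyperbolic case $T$ has large positive eigenvalues.
The next lemma shows that they matter little on average, provided that $a$ is spread out.

\begin{lm}\label{Lm:Average}
 If $S$ is hyperbolic, then
 \[
  \sum_y\rho(y)\ip{T_1a_y}{a_y}\lesssim q^{m-1}+\min\left\{q^m,\ q^{2m}\|a\|_4^4\right\}.
 \]
\end{lm}

\begin{proof}
 The sum is at most $2q^m$ by Lemma~\ref{Lm:T}.
 For the other bound we may replace $T_1$ by $T_0$, which changes the sum by $q^{m-1}$.
 For $o\in V$, put $v_o(\eta)=a(\eta)a(2o-\eta)$.
 Then $\sum_o\|v_o\|_2^2=1$, and
 \[
  \sum_y\rho(y)\ip{T_0a_y}{a_y}
  =\sum_{\eta_1+\eta_2=\eta_3+\eta_4}T_0(\eta_1,\eta_3)a(\eta_1)a(\eta_2)\overline{a(\eta_3)a(\eta_4)}
  =\sum_o\ip{T_0v_o}{v_o}.
 \]
 Write $F(o+w)=F(o)+l_o(w)+Q(w)$ with $l_o$ linear.
 The points $o\pm w$ both lie on $S$ precisely when $l_o(w)=0$ and $Q(w)=-F(o)$.
 In that case, their difference is singular precisely when $-4F(o)\in\mc$.

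 Suppose that $-4F(o)\notin\mc$, so in particular $F(o)\neq0$.
 Then $\ker l_o$ has dimension $2m$, and $Q$ is non-degenerate on it.
 Indeed, for a paraboloid $\ker l_o$ is a complement to the last coordinate axis, and for a sphere $\ker l_o=o^\perp$ with $Q(o)\neq0$.
 So $Q(w)+F(o)t^2$ defines a parabolic quadric $\mq^0(2m,q)$ on $\ker l_o\oplus\FF_q$.
 The map $o+w\mapsto\langle(w,1)\rangle$ sends the support of $v_o$ into this quadric, and turns $T_0$ into an orthogonality matrix.
 By Lemma~\ref{Lm:Isotropic}, $\ip{T_0v_o}{v_o}\leq q^{m-1}\|v_o\|_2^2$.

 For the other $o$ we use $T_0\preceq q^mI$.
 Since $T\preceq4q^mI$ by Lemma~\ref{Lm:T}, their total weight is
 \[
  \sum_{-4F(o)\in\mc}\|v_o\|_2^2
  =\sum_{\eta-\eta'\text{ singular}}|a(\eta)|^2|a(\eta')|^2
  =\frac{|\mc|}q+\ip{T|a|^2}{|a|^2}
  \leq\frac2q+4q^m\|a\|_4^4.
 \]
 Altogether, $\sum_o\ip{T_0v_o}{v_o}\leq3q^{m-1}+4q^{2m}\|a\|_4^4$.
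\end{proof}

We call the hyperplanes $y_d=t$ of $V$ \emph{slices}.
If $S$ is a paraboloid, then every slice has $\rho$-measure exactly $1/q$, by Parseval's identity in $d-1$ variables.

\begin{lm}\label{Lm:Error}
 Let $h$ be the characteristic function of a set $G\subseteq V$ with $|G|\leq\delta q^{\frac{d+2}2}$, where $\delta\leq1$.
 If $S$ is a paraboloid, suppose that $G$ has at most $q^{d/2}$ points in every slice.
 Define $e$ by $\widehat e(x)=\big([x\text{ is singular}]-\frac{|\mc|}q\big)\widehat h(x)$.
 Then
 \[
  \sum_ye(y)\rho(y)=q^{-d}\sum_{y\in G}\ip{Ta_y}{a_y}
  \qquad\text{and}\qquad
  \sum_y|e(y)|^2\rho(y)\leq16q\delta.
 \]
\end{lm}

\begin{proof}
 By \eqref{Eq:Parseval}, the first sum equals $\sum_{\zeta,\eta\in S}T(\zeta,\eta)\widehat h(\zeta-\eta)a(\eta)\overline{a(\zeta)}$.
 Inserting the definition of $\widehat h$ gives the identity.
 Next, $e=K*h$ with
 \[
  K(y)=q^{-d-1}\sum_{c\in\mc}\sum_{t\neq0}\sum_{x\in V}\psi\big(t(Q(x)-c)+x\cdot y\big).
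 \]
 For a sphere, Result~\ref{Res:Gauss} gives $|K|\leq4q^{-\frac{d+1}2}$, so $|e|^2\leq16q\delta^2$ everywhere.
 For a paraboloid, $K(y)=0$ unless $y_d=0$, and Result~\ref{Res:Gauss} gives $|K|\leq q^{-m}$.
 If $G$ has $N_t$ points in the slice $y_d=t$, then $|e|\leq q^{-m}N_t$ on that slice.
 Hence $\sum_y|e(y)|^2\rho(y)\leq q^{-d}\sum_tN_t^2\leq q^{-d/2}|G|\leq q\delta$.
\end{proof}

\subsection{The size of the level sets}

For $g\in\CC^S$, define
\[
 \Delta(g)=\begin{cases}
  0&\text{if $S$ is elliptic},\\
  \min\left\{q^{\frac{3-d}2}\|g\|_{L^2}^4,\ q^{2-d}\|g\|_{L^4}^4\right\}&\text{if $S$ is hyperbolic}.
 \end{cases}
\]

\begin{thm}\label{Thm:Level}
 For every $g\in\CC^S$ and $t>0$,
 \[
  |\{y\in V:|Eg(y)|\geq t\}|\lesssim t^{-2}\|g\|_{L^2}^2+t^{-4}\left(q^{1-\frac d2}\|g\|_{L^2}^4+\Delta(g)\right).
 \]
\end{thm}

\begin{proof}
 We may assume that $\|g\|_{L^2}=1$.
 Take $a=|S|^{-1/2}g$ and $\lambda=t^2|S|q^{-d}$.
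 The set in the theorem is $\{y:\rho(y)\geq\lambda\}$.
 Let $N$ be its size, and put $\delta=Nq^{-\frac{d+2}2}$.
 We claim that
 \begin{equation}\label{Eq:Claim}
  \lambda N\lesssim\frac1q+\sqrt\delta+\frac1\lambda\left(q^{-\frac{d+2}2}+q^{-2}\Delta(g)\right).
 \end{equation}
 Since $\lambda N\leq1$, we may assume that $\delta\leq1$.
 For a sphere, let $G=\{y:\rho(y)\geq\lambda\}$.
 For a paraboloid, obtain $G$ from this set by deleting the slices in which it has more than $q^{d/2}$ points.
 There are at most $q\delta$ such slices, so in both cases $\lambda N\leq\rho(G)+\delta$.

 Let $h$ and $e$ be as in Lemma~\ref{Lm:Error}.
 The function $h'=\big(1-\frac{|\mc|}q\big)h-e$ has Fourier transform $H(x)=[x\text{ is regular}]\,\widehat h(x)$, so $\|H\|_2^2\leq q^{-d}N$.
 By \eqref{Eq:Parseval}, the Cauchy--Schwarz inequality, Proposition~\ref{Prop:Regular}, and Lemma~\ref{Lm:Error},
 \[
  \Big|\sum_yh'(y)\rho(y)\Big|^2
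  \leq\sum_{\zeta\in S}|(H*a)(\zeta)|^2
  \lesssim\frac1q\sum_y|h'(y)|^2\rho(y)+\delta
  \lesssim\frac{\rho(G)}q+\delta.
 \]
 Let $\tau=\max\{0,\sum_ye(y)\rho(y)\}$.
 Since $1-\frac{|\mc|}q\geq\frac13$, we find that $\rho(G)\lesssim\sqrt{\rho(G)/q}+\sqrt\delta+\tau$, and therefore
 \[
  \rho(G)\lesssim\frac1q+\sqrt\delta+\tau.
 \]
 We bound $\tau$ using Lemmas~\ref{Lm:T} and~\ref{Lm:Error}.
 If $S$ is elliptic, then $\tau\leq2Nq^{m-1-d}\leq2\delta$.
 If $S$ is hyperbolic, we use that $T_1\succeq0$ and that $\rho\geq\lambda$ on $G$.
 Together with Lemma~\ref{Lm:Average}, this gives
 \[
  \tau\leq\frac{2q^{-d}}\lambda\sum_{y\in V}\rho(y)\ip{T_1a_y}{a_y}
  \lesssim\frac1\lambda\left(q^{-\frac{d+3}2}+\min\left\{q^{-\frac{d+1}2},\ q^{-1}\|a\|_4^4\right\}\right).
 \]
 As $\|a\|_4^4=|S|^{-1}\|g\|_{L^4}^4$, the minimum is $\lesssim q^{-2}\Delta(g)$.
 This proves \eqref{Eq:Claim}.

 Whichever of the three terms on the right of \eqref{Eq:Claim} is the largest, it follows that
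 \[
  N\lesssim\frac1{q\lambda}+\frac1{\lambda^2}\left(q^{-\frac{d+2}2}+q^{-2}\Delta(g)\right).
 \]
 Since $\lambda\gtrsim t^2/q$, this is the required bound.
\end{proof}

\section{Extension estimates}\label{Sec:Ext}

\begin{thm}\label{Thm:Main}
 Let $q$ be an odd prime power, let $d\geq3$ be odd, and let $S$ be a paraboloid or a sphere in $\FF_q^d$.
 Suppose that $r\geq2+\frac4d$.
 \begin{enumerate}
  \item If $S$ is elliptic, then $R^*(2\to r)\lesssim1$.
  \item If $S$ is hyperbolic and $1\leq p\leq\infty$, then $R^*(p\to r)\lesssim1$ whenever
  \begin{equation}\label{Eq:Line}
   \frac{d+1}r\leq(d-1)\Big(1-\frac1p\Big).
  \end{equation}
  If \eqref{Eq:Line} fails, then $R^*(p\to r)$ tends to infinity with $q$.
 \end{enumerate}
\end{thm}

Both parts follow by integrating Theorem~\ref{Thm:Level}.
Take $r=2+\frac4d$, so that $2<r<4$.
Let $N(t)$ be the number of $y$ with $|Eg(y)|\geq t$.
Then $N(t)=0$ for $t>\|g\|_{L^2}$, and Parseval's identity gives $N(t)\lesssim qt^{-2}\|g\|_{L^2}^2$.
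For $A_1,A_2>0$, splitting the integral at $t=\sqrt{A_2/A_1}$ shows that
\[
 \int_0^\infty t^{r-1}\min\left\{A_1t^{-2},A_2t^{-4}\right\}dt\lesssim A_1^{1-\frac2d}A_2^{\frac2d}.
\]
We apply this with $A_1=q\|g\|_{L^2}^2$ and $A_2=q^{1-\frac d2}\|g\|_{L^2}^4+\Delta(g)$.
The remaining term $t^{-2}\|g\|_{L^2}^2$ of Theorem~\ref{Thm:Level} only has to be integrated over $t\leq\|g\|_{L^2}$.
We obtain
\begin{equation}\label{Eq:Integrated}
 \|Eg\|_r^r=r\int_0^\infty t^{r-1}N(t)\,dt
 \lesssim\|g\|_{L^2}^r+\left(q\|g\|_{L^2}^2\right)^{1-\frac2d}\Delta(g)^{\frac2d}.
\end{equation}

\subsection{The elliptic case}

Here $\Delta(g)=0$, so \eqref{Eq:Integrated} states that $R^*\left(2\to2+\frac4d\right)\lesssim1$.
Since $\|Eg\|_r$ decreases with $r$, part (1) of Theorem~\ref{Thm:Main} follows.

\subsection{The hyperbolic case}

Keep $r=2+\frac4d$, and let $p=\frac{2(d-1)(d+2)}{d^2+d-4}$, which gives equality in \eqref{Eq:Line}.
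Then $2<p<r$, and $\Lambda=q^{m/p}$ satisfies
\[
 \Lambda^{r-p}=q^{1-\frac2d},
 \qquad
 \Lambda^{(2-p)\frac r2}=q^{-\frac1d}.
\]
The two terms in the definition of $\Delta$ turn \eqref{Eq:Integrated} into the two estimates
\begin{align}
 \|Eg\|_r^r&\lesssim q^{\frac1d}\|g\|_{L^2}^r,\label{Eq:Tall}\\
 \|Eg\|_r^r&\lesssim\|g\|_{L^2}^r+q^{\frac2d-1}\|g\|_{L^2}^{2-\frac4d}\|g\|_{L^4}^{\frac8d}.\label{Eq:Wide}
\end{align}

Suppose that $\|g\|_{L^p}=1$.
We split $g$ according to the size of its values.
Let $g_\infty$ be the part where $|g|>\Lambda$, and let $g_1$ be the part where $|g|\leq1$.
For each power of two $s$ with $2\leq s\leq2\Lambda$, let $g_s$ be the part where $s/2<|g|\leq\min\{s,\Lambda\}$.

Since $\|g_\infty\|_{L^2}^2\leq\Lambda^{2-p}$, estimate \eqref{Eq:Tall} gives $\|Eg_\infty\|_r\lesssim1$.
For finite $s$, including $s=1$, we have $\|g_s\|_{L^2}^2\lesssim s^{2-p}$ and $\|g_s\|_{L^4}^4\leq s^{4-p}$.
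So \eqref{Eq:Wide} gives
\[
 \|Eg_s\|_r^r\lesssim s^{(2-p)\frac r2}+q^{\frac2d-1}s^{r-p}=s^{(2-p)\frac r2}+(s/\Lambda)^{r-p}.
\]
Take $r$-th roots and sum over $s$.
Because $2<p<r$ and $1\leq s\leq2\Lambda$, both terms give geometric series with bounded sum.
Hence $R^*(p\to r)\lesssim1$.

Riesz--Thorin interpolation with the trivial bound $R^*(1\to\infty)\leq1$ gives all pairs with $r\geq2+\frac4d$ and equality in \eqref{Eq:Line}.
The other pairs satisfying \eqref{Eq:Line} follow because $\|g\|_{L^p}$ increases with $p$.

Conversely, as in \cite{MT}, let $g$ be the characteristic function of an $m$-dimensional affine subspace in $S$.
Then $|Eg|=q^m/|S|$ on $q^{m+1}$ points, while $\|g\|_{L^p}=(q^m/|S|)^{1/p}$.
So for arbitrary exponents $R^*(p\to r)\gtrsim q^{\frac{m+1}r-m(1-\frac1p)}$, and the power of $q$ is positive if \eqref{Eq:Line} fails.
This completes the proof of Theorem~\ref{Thm:Main}.

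\end{document}
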